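# Estimating the edit distance of a stream in subpolynomial space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the asymmetric streaming model, a string $x$ is read once from left to right, a string $y$ is available in read-only memory, and the goal is to estimate their edit distance. Let $n$ bound the two lengths. For all constants $\varepsilon,\delta>0$, we give a randomized algorithm that computes a $(1+\varepsilon)$-approximation using $O(n^\delta)$ bits. Earlier $(1+\varepsilon)$-approximations used about $\sqrt n$ space, and the best factor known in space $n^\delta$ was $2^{O(1/\delta)}$. Given an upper bound $k$ on the distance, our algorithm uses $O(k^\delta\log^2 n)$ bits. It also estimates the length of the longest common subsequence to within $\varepsilon n$, over any alphabet, in space $O(n^\delta)$.

## 1. Introduction

The *edit distance* $\mathrm{ed}(x,y)$ is the least number of insertions, deletions and substitutions that turn $x$ into $y$. If substitutions are forbidden, the distance is $|x|+|y|-2\,\mathrm{lcs}(x,y)$, where $\mathrm{lcs}$ is the length of the longest common subsequence (LCS). Everything below holds for both versions. We write $d=\mathrm{ed}(x,y)$, and assume that $|x|,|y|\le n$ and that a letter takes $O(\log n)$ bits.

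The textbook dynamic program reads $x$ once and stores one column of its table. Saks and Seshadhri [SS13b] introduced the *asymmetric streaming model* to study how much of this memory is needed. The algorithm makes one pass over $x$, has random access to $y$, and is charged for its working space. They achieved additive error $\varepsilon n$ in space $\tilde O(\sqrt n)$.

Cheng et al. [CFH+21] obtained a $(1+\varepsilon)$-approximation in space $\tilde O(\sqrt n)$, and a $2^{O(1/\delta)}$-approximation in space $\tilde O(n^\delta)$. Li and Zheng [LZ21] reduced the latter space bound to $\tilde O(d^\delta)$. These results leave open whether high accuracy and small space can be had together. This was unknown even for additive error $\varepsilon n$. We show that they can.

**Theorem 1.1.** *Fix $\varepsilon,\delta>0$. There is a randomized one-pass asymmetric streaming algorithm that takes a parameter $k\ge1$, uses $O(k^\delta\log^2n)$ bits, and outputs $\mathrm{est}\in\mathbb R\cup\{\infty\}$. With probability at least $3/4$,*

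- *$\mathrm{est}\ge d$, and*
- *if $d\le k$, then $\mathrm{est}\le(1+\varepsilon)d$.*

*In particular, for all constants $\varepsilon,\delta>0$, edit distance has a $(1+\varepsilon)$-approximation in space $O(n^\delta)$.*

The version without substitutions gives a result for LCS.

**Theorem 1.2.** *Fix $\varepsilon,\delta>0$. There is a randomized one-pass asymmetric streaming algorithm that uses $O(n^\delta)$ bits and, with probability at least $3/4$, estimates $\mathrm{lcs}(x,y)$ to within $\varepsilon n$.*

Taking the median of parallel copies reduces the failure probability. We optimize only space: the running time is $n^{O(\log n)}$, and the constants depending on $\varepsilon$ and $\delta$ are very large.

### 1.1 Related work and relation to other models

Our starting point is the sublinear-time algorithm of Saks and Seshadhri [SS13a] for the longest increasing subsequence (LIS). It uses a hierarchy of estimators governed by a dichotomy. Either a subproblem can be split safely and sampled, or a dynamic program over the next weaker estimator makes progress. We use such a hierarchy to save space.

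Andoni, Krauthgamer and Onak [AKO10] introduced hierarchical sampling of one string for edit distance, and obtained a polylogarithmic approximation. Mao and Rubinstein [MR26] gave approximation schemes for edit distance and LCS in time $n^2/2^{\log^{\Omega(1)}n}$. They observed that an alignment is nearly straight at most scales, and that this permits sampling. Lemma 5.5 is a form of their observation.

A recent preprint [OAI26] gives a $(1+\varepsilon)$-approximation in time $n^{1+o(1)}$. As far as we know, the idea of using online prediction to choose among nearby alignments, across rounds of refinement, belongs to that work. These three algorithms have random access to both strings, and we use none of their theorems.

Our coarse summaries are the triangle-inequality summaries of [CFH+21, LZ21]. Our reweighting rule is in the style of Clarkson [Cla95].

For binary LCS, [LZ21] obtains a factor slightly above $1/2$ in space $n^\delta$. Theorem 1.2 gives a factor $1-\varepsilon$, over any alphabet, whenever the LCS has length $\Omega(n)$. It gives no multiplicative guarantee for a short LCS.

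### 1.2 Obstacles to saving space

A natural approach is to cut $x$ into $b$ blocks and keep a rounded column of the dynamic program between blocks. Rounding errors add up, so each must be at most $\varepsilon d/b$. This takes about $b/\varepsilon$ entries. Storing the current block takes $n/b$ space, so the total is at least $\sqrt n$. Recursion alone does not help, because a short block must still be compared with many locations in $y$ at once.

One can instead replace each block by the closest substring of $y$. This serves all locations together. However, the replacement error is comparable to the distance being measured, so a constant factor is lost at every level of recursion.

Finally, one can evaluate only a sample of the blocks. A dynamic program then favors alignments that are cheap on the sample. Restricting it to straight alignments prevents this. But our recursion has almost $\log n$ levels, and the cost of straightening can be afforded at only a small fraction of them.

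## 2. The algorithmic idea and intuition

Arrange the blocks of $x$ in an $M$-ary tree of height $H$. For each block we want a table of its distances to substrings of $y$. The table is divided into *cells* according to the location in $y$.

**Boosting by levels.** Each block has tables $U_0\ge U_1\ge\dots\ge U_T$ of increasing quality, where $U_0$ comes from a coarse summary. As in [SS13a], a cell at level $t$ consults level $t-1$ in all children, and level $t$ only in sampled children.

Different cells sample different children. A cell depends on $O(M)$ cells of each child, but samples a given child with probability at most $m/M$, where $m$ is tiny. So, at any moment of the stream, descending the tree multiplies the number of active cells by $O(m)$, and descending a level multiplies it by $O(M)$. The space is roughly $O(m)^HM^T$. We therefore need $T$ to be a small fraction of $H$.

**Sampling only the improvements.** The dynamic program over level $t-1$ passes every improvement from the children to the parent, one level late. Alone, it would need $T\approx H$. We use the sample to pass most improvements up without delay. For a fixed alignment, we take its cost at level $t-1$ and subtract a cautious estimate of the improvement at level $t$. Whatever we miss is recovered at the next level. Thus caution causes delay, but no lasting error.

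**Choosing the alignment.** At most nodes the optimal alignment lies in a narrow band around a straight line. The band holds too many alignments to estimate them all from one sample. We keep weights on them, determined by the earlier levels, and report a low weighted quantile of the estimates. Costs within the band are close to one another. This allows rapid reweighting, and keeps the total delay small.

**Bounding the delay.** The cautious estimate misses improvements that are concentrated in a few children. In that case, the level at which an improvement occurs reveals information about the child it came from. An entropy argument limits how often this can happen along the tree.

## 3. Preliminaries

### 3.1 Basic definitions

Logarithms are to base 2, and $s^+=\max(s,0)$. A function of $(a,b)$ is *$L$-Lipschitz* if its values at $(a,b)$ and $(a',b')$ differ by at most $L(|a-a'|+|b-b'|)$.

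Pad $y$ on both sides with a new letter. For a string $u$ and integers $p,q$, define
$$
\mathrm{cost}(u;p,q)=\begin{cases}\mathrm{ed}(u,y(p,q])&p\le q,\\ |u|+p-q&p>q.\end{cases}
$$
A *block* is a possibly empty substring $I=x(i,j]$, together with its position. For integer *shifts* $a,b$, put $c_I(a,b)=\mathrm{cost}(I;i+a,j+b)$. We extend this to real shifts by
$$
c_I(a,b)=\min_{a',b'\in\mathbb Z}\big(c_I(a',b')+|a-a'|+|b-b'|\big). \tag{1}
$$
Note that $d=c_x(0,|y|-|x|)$.

**Proposition 3.1.** *The function $c_I$ is 1-Lipschitz, and $c_I(a,b)\ge|a-b|$. For adjacent blocks $I,J$, we have $c_{IJ}(a,e)\le c_I(a,b)+c_J(b,e)$.*

*Proof.* Consider integer shifts first. The first two statements follow from the definition. For the third we need
$$
\mathrm{cost}(uv;p,r)\le\mathrm{cost}(u;p,q)+\mathrm{cost}(v;q,r).
$$
If $p\le q\le r$, concatenate the alignments. If $q<p$, the left side is at most $|u|+\mathrm{cost}(v;p,r)\le|u|+(p-q)+\mathrm{cost}(v;q,r)$. The case $q>r$ is symmetric. All three statements pass through (1) by the triangle inequality. ∎

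### 3.2 Phrases and the function near

Let $\mathrm{near}(u)$ be the least distance from $u$ to a substring of the unpadded $y$. Splitting an alignment shows that
$$
\mathrm{near}(uv)\ge\mathrm{near}(u)+\mathrm{near}(v),\qquad \mathrm{near}(x)\le d. \tag{2}
$$

Parse $x$ into *phrases* by repeatedly removing the shortest prefix that is not a substring of $y$. Any remainder forms a final, incomplete phrase. A phrase is a substring of $y$ followed by at most one letter, so it can be found online and stored in $O(\log n)$ bits. Every complete phrase has $\mathrm{near}\ge1$. Hence there are at most $d+1$ phrases.

The distance between two strings of length $O(n)$ that are stored as lists of such pieces can be computed with $O(\log^2n)$ further bits. Halve one string, try every cut of the other, and recurse.

## 4. The main theorem

Our algorithm, **Estimate**, takes a guess $N$ for the distance and has additive error $\varepsilon N$. From now on $\varepsilon,\delta\in(0,1)$ are fixed, and $o(1)$ refers to $N\to\infty$.

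**Theorem 4.1.** *There is a constant $N_0$ such that, for every power of two $N$ with $N_0\le N\le4n$, **Estimate**$(N)$:*

- *makes one pass and uses $N^{\delta+o(1)}\log^2n$ bits, and*
- *outputs a value that, with probability at least $9/10$, is at least $d-\varepsilon N$ and, if $d<N$, is at most $d+\varepsilon N$.*

The theorems of the introduction follow.

*Proof of Theorem 1.1.* We may assume $k\le2n$. Store the first $N_0$ phrases. If these are all of $x$, output $d$ exactly. This covers the case $d<N_0$.

In parallel, for each power of two $N\in[N_0,2k]$, let $e_N$ be the median of $O(\log k)$ copies of **Estimate**$(N)$. With probability at least $3/4$, all the $e_N$ satisfy the bounds of Theorem 4.1. Output $\min_N(e_N+\varepsilon N)$, or $\infty$ if there is no such $N$. Every term is at least $d$. If $N_0\le d\le k$, the term with $d<N\le2d$ is at most $(1+4\varepsilon)d$. Now rescale $\varepsilon$ and $\delta$. ∎

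*Proof of Theorem 1.2.* Apply Theorem 1.1 without substitutions and with $k=2n$. Output $(|x|+|y|-\mathrm{est})/2$. ∎

We use the following parameters. The first four are constants.

| Name | Symbol | Value |
|---|---|---|
| Summary depth | $D$ | $\lceil1/\delta\rceil$ |
| Initial error | $A$ | $2^{D+1}$ |
| Cost threshold | $K$ | $\lceil4A/\varepsilon\rceil$ |
| Trimming parameter | $\alpha$ | a power of two below $1/4$ with $\frac3{\log(1/2\alpha)}+4\alpha\le\frac{\varepsilon\delta}{4A}$ |
| Arity | $M$ | $2^{\lfloor(\log\log N)/10\rfloor}$ |
| Height | $H$ | $\lfloor\log N/\log M\rfloor$ |
| Top level | $T$ | $\lceil\delta H\rceil$ |
| Sample size | $m$ | $(\log M)^2$ |

We always take $N$ to be sufficiently large. In particular, $M^9\le H\le M^{11}$, and $2\alpha M$ is an integer.

The *block tree* is the complete $M$-ary tree of height $H$. A node $I$ at depth $j$ has *span* $\ell(I)=N/M^j$ and *weight* $\mathrm{wt}(I)=\ell(I)/N$. Leaves have an integer span $\lambda<M$. The internal nodes have total weight $H$. We write $I_1,\dots,I_M$ for the children of $I$, and $\ell$ for $\ell(I)$ when the node is clear.

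## 5. Algorithmic and analytical building blocks

### 5.1 Conventions for random bits

Each internal node $I$ has its own independent *seed*. The seed assigns to every integer $z$ a list $R_I(z)$ of $m$ independent uniform elements of $[M]$. We require that the lists of any $\kappa=3\log N$ integers, distinct modulo $N^2$, be independent. A random polynomial of degree less than $\kappa$ over the field with $N^2$ elements achieves this with $O(\log^2N)$ bits.

The algorithm draws a seed when it reaches the node. In the analysis we regard all seeds as drawn in advance.

### 5.2 Tail bounds and trimmed means

For a list $X$ of nonnegative numbers, let $G_X(s)$ be the fraction of its entries that exceed $s$.

**Proposition 5.1** (Dvoretzky–Kiefer–Wolfowitz inequality [Mas90]). *If $X'$ consists of $m$ independent uniform entries of $X$, then $\Pr[\sup_s|G_{X'}(s)-G_X(s)|>\alpha]\le2e^{-2\alpha^2m}$.*

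Define
$$
\mathrm{trim}_\beta(X)=\int_0^\infty(G_X(s)-\beta)^+\,ds.
$$
Thus $\mathrm{trim}_0$ is the mean. If $\beta|X|$ is an integer, then $|X|\,\mathrm{trim}_\beta(X)$ is the sum of all but the $\beta|X|$ largest entries. Comparing integrands gives:

**Corollary 5.2.** *With probability at least $1-2e^{-2\alpha^2m}$, we have $\mathrm{trim}_{2\alpha}(X)\le\mathrm{trim}_\alpha(X')\le\mathrm{trim}_0(X)$.*

**Proposition 5.3.** *Let $Y$ be a sum of $\kappa$-wise independent indicators, and let $\mu>0$ satisfy $\mathbb EY\le\mu$. Then $\Pr[Y\ge2\mu+\kappa]\le2^{-\kappa}$.*

*Proof.* The product $Y(Y-1)\cdots(Y-\kappa+1)$ is nonnegative and has expectation at most $\mu^\kappa$. On the stated event it is at least $(2\mu)^\kappa$. ∎

### 5.3 Summaries and the subroutine Segment

The subroutine **Segment** assigns a block of $x$ to each node, so that the blocks of the children partition that of the parent. We identify a node with its block. The span acts as a budget for edits, and need not be related to the length of the block.

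The subroutine traverses the tree in depth-first order. The *open* nodes form a path from the root to a leaf. Each open internal node keeps lists $L_0,\dots,L_D$ of *pieces*, and a counter $e$, initially zero. Its *summary* is the concatenation of $L_D,\dots,L_0$. Let $B=\lfloor N^{1/D}\rfloor+1$.

> **Segment.** For each phrase:
> 1. If the root is closed, abort.
> 2. Store the phrase in the open leaf, and append it to $L_0$ in every open internal node.
> 3. In each open internal node, while some $L_j$ has $B$ pieces, *merge* them: empty $L_j$, append to $L_{j+1}$ a substring of $y$ closest to their concatenation, and add the distance to $e$. If now $e>2^D\ell$, undo this node's merges for this phrase. We say that the node *overflows*.
> 4. A leaf is *full* if it has $\lambda$ phrases. An internal node is *full* if it overflows or all its children are full. If an open node is full, close the highest such node and its subtree. Then open the path to the next leaf, if there is one.
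>
> At the end of the stream, close all remaining nodes. Nodes that receive no phrase are still traversed, and have empty blocks.

**Lemma 5.4.** *If $d<N$, **Segment** does not abort. In any run that does not abort, each internal node $I$ has a summary of $O(N^\delta\log n)$ bits, from which one can evaluate a 1-Lipschitz function $U_0^I$ satisfying*
$$
c_I\le U_0^I\le c_I+A\ell(I).
$$

*Proof.* A node receives at most $N<B^D$ phrases. So $L_D$ stays empty, and the space bound follows.

A piece in $L_j$ stands for a substring $u$ of $x$. Its *charge* is the total added to $e$ by the merges that produced it. The charge bounds the distance from the piece to $u$. We claim that it is at most $(2^j-1)\,\mathrm{near}(u)$. This is clear for $j=0$.

Suppose that $B$ pieces of $L_j$, together standing for $u$, are merged. By (2), their charges sum to some $E\le(2^j-1)\,\mathrm{near}(u)$. Their concatenation is within $E+\mathrm{near}(u)$ of a substring of $y$. The new charge is therefore at most $2E+\mathrm{near}(u)$, which proves the claim.

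It follows that $e\le2^D\mathrm{near}(I)$, even before any merges are undone. So a node that overflows has $\mathrm{near}(I)>\ell(I)$. By (2) and induction, every full node made of complete phrases has $\mathrm{near}(I)\ge\ell(I)$. An abort thus implies $d\ge N$.

Finally, the summary $\hat u$ of $I=x(i,j]$ is within distance $2^D\ell$ of $I$. Set $U_0^I(a,b)=\mathrm{cost}(\hat u;i+a,j+b)+2^D\ell$, and extend to real shifts as in (1). ∎

### 5.4 The dichotomy lemma

Suppose $d<N$, and fix an optimal alignment. It cuts $y$ into consecutive substrings, one for each leaf, whose distances to the leaf blocks sum to $d$. Let $c^*(I)$ be the sum of these distances below $I$. Let $a_I,b_I$ be the shifts of the cuts at the two ends of $I$. Then
$$
|a_I-b_I|\le c_I(a_I,b_I)\le c^*(I).
$$

Call $I$ *expensive* if $c^*(I)>K\ell(I)$. The root is not expensive. Delete all proper descendants of expensive nodes. The leaves of the remaining tree are *terminal*, and its other nodes are *live*. A live node is *straight* if
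$$
\Big|b_{I_i}-a_I-\frac iM(b_I-a_I)\Big|\le\frac{\ell}{2M^3}\qquad\text{for all }i\in[M],
$$
and is *crooked* otherwise.

At a straight node we will be able to sample. A crooked node uses up a definite part of a bounded potential.

**Lemma 5.5.** *The crooked nodes have total weight at most $4KM^7=o(H)$.*

*Proof.* Let $\sigma(I)=(b_I-a_I)/\ell(I)$. This is the mean of the $\sigma(I_i)$. If $I$ is crooked, the mean of $|\sigma(I_i)-\sigma(I)|$ exceeds $1/(2M^3)$. Hence
$$
\frac1M\sum_i\sigma(I_i)^2-\sigma(I)^2>\frac1{4M^6}.
$$
The left side is nonnegative at every live node. Its weighted sum over the live nodes telescopes to at most $\sum_J\mathrm{wt}(J)\sigma(J)^2$, where $J$ ranges over terminal nodes. The parent of $J$ is not expensive, so $|\sigma(J)|\le KM$. Also $\sum_J\mathrm{wt}(J)|\sigma(J)|\le d/N<1$. So the sum is at most $KM$. ∎

### 5.5 Quantiles and reweighting

Given positive weights on a finite set, the *$\beta$-quantile* of a function $f$ is the least $v$ such that $\{f\le v\}$ carries at least a $\beta$ fraction of the weight.

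Let $\Pi$ be a finite set and $W>0$. Let $Z_1,\dots,Z_T:\Pi\to\mathbb R$ satisfy $\max Z_t-\min Z_t\le W$. Let $\mathrm{best}_0\ge\dots\ge\mathrm{best}_T$ be numbers with $\mathrm{best}_t\le\min Z_t$ for $t\geq1$. Starting from $w_1\equiv1$, let $q_t$ be the $2\alpha$-quantile of $Z_t$ under $w_t$, and set
$$
r_t(\pi)=\big(\min(q_t,\mathrm{best}_{t-1})-Z_t(\pi)\big)^+,\qquad
w_{t+1}(\pi)=w_t(\pi)\Big(1+\frac{r_t(\pi)}W\Big). \tag{3}
$$

**Lemma 5.6.** *For every $\pi\in\Pi$,*
$$
\sum_{t=1}^Tr_t(\pi)\le W\log|\Pi|+4\alpha(\mathrm{best}_0-\mathrm{best}_T).
$$

*Proof.* We have $r_t\le W$, and $\log(1+s)\ge s$ on $[0,1]$. So $\log w_{T+1}(\pi)\ge\sum_tr_t(\pi)/W$.

On the other hand, $r_t\le\mathrm{best}_{t-1}-\mathrm{best}_t$. Moreover $r_t$ is positive only on $\{Z_t<q_t\}$, which carries less than a $2\alpha$ fraction of the weight. Since $\log(1+s)\le2s$, step $t$ increases the logarithm of the total weight by at most $4\alpha(\mathrm{best}_{t-1}-\mathrm{best}_t)/W$. The total weight starts at $|\Pi|$. ∎

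## 6. The approximation algorithm

We first define the tables $U_t^I$ for all nodes, all shifts and all levels $0\le t\le T$. We then specify the small part of them that is actually computed.

### 6.1 The tables

A leaf stores its block exactly, and we set $U_t^I=c_I$ for every $t$. Now let $I$ be internal, and put $g=\ell/M^{12}$.

- A *state* is a pair $(a,b)$ of multiples of $g$ with $|a-b|\le2K\ell$. It belongs to *cell* $z=\lfloor a/\ell\rfloor$.
- A *path* for this state is a sequence $\pi=(p_0,\dots,p_M)$ of multiples of $g/M$, with $p_0=a$, $p_M=b$ and $|p_i-a|\le2K\ell$ for all $i$.
- A path is *narrow* if $|p_i-a-\frac iM(b-a)|\le\ell/M^3$ for all $i$. The set $\Pi$ of narrow paths contains the straight line, and $|\Pi|\le M^{11M}$.

Fix a state in cell $z$. Define
$$
C_t(\pi)=\sum_{i=1}^MU_t^{I_i}(p_{i-1},p_i),\qquad \mathrm{best}_t=\min_\pi C_t(\pi),
$$
where the minimum is over all paths. For $t\ge1$, let $X_t(\pi)$ be the list of the $M$ *improvements* $(U_{t-1}^{I_i}-U_t^{I_i})(p_{i-1},p_i)$. Let $X'_t(\pi)$ list its entries at the indices in $R_I(z)$. Put
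$$
\begin{aligned}
Z_t(\pi)&=C_{t-1}(\pi)-M\,\mathrm{trim}_{2\alpha}(X_t(\pi)),\\
\hat Z_t(\pi)&=C_{t-1}(\pi)-M\,\mathrm{trim}_{\alpha}(X'_t(\pi)).
\end{aligned}
$$
The state has values $V_0^I(a,b),\dots,V_T^I(a,b)$, beginning with $V_0^I(a,b)=U_0^I(a,b)$.

> **Refine**$_t(I,a,b)$. Output: $V_t^I(a,b)$.
> 1. Compute $\mathrm{best}_0,\dots,\mathrm{best}_{t-1}$.
> 2. Compute the weights $w_t$ on $\Pi$ from $Z_1,\dots,Z_{t-1}$ by (3), with $W=8\ell/M^2$.
> 3. Let $\hat q_t$ be the $\alpha$-quantile of $\hat Z_t$ under $w_t$.
> 4. Return $\max\big(U_0^I(a,b)-A\ell,\ \min(V_{t-1}^I(a,b),\mathrm{best}_{t-1},\hat q_t)\big)$.

This uses level $t$ only in the sampled children. Finally, for arbitrary shifts, let
$$
U_t^I(a,b)=\min\Big(U_0^I(a,b),\ \min_{\text{states }(a',b')}\big(V_t^I(a',b')+2|a-a'|+2|b-b'|\big)\Big). \tag{4}
$$

**Proposition 6.1.** *The function $U_t^I$ is 2-Lipschitz, is nonincreasing in $t$, and is at least $U_0^I-A\ell$. Only states with $|a-a'|\le A\ell$ matter in (4).*

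*Proof.* The Lipschitz bound is immediate from (4). By Step 4, $V_t^I$ is nonincreasing in $t$ and at least $U_0^I-A\ell$. Since $U_0^I$ is 1-Lipschitz, the term of $(a',b')$ in (4) is at least $U_0^I(a,b)-A\ell+|a-a'|+|b-b'|$. ∎

In particular, improvements are nonnegative. Also, the states in cell $z$ of $I$ depend only on those cells of a child that meet
$$
\big[(z-2K)\ell-A\ell/M,\ (z+1+2K)\ell+A\ell/M\big].
$$
We call these the cells *under* $z$. Each child has at most $C M$ of them, where $C=4K+2$.

### 6.2 Description and pseudocode for Estimate

For $1\le t\le T$, the *demand set* $\mathcal D_t(I)$ consists of the cells of $I$ whose states are evaluated up to level $t$. We put $\mathcal D_{T+1}(I)=\emptyset$.

> **Estimate**$(N)$.
> 1. Run **Segment**, and output $\infty$ if it aborts. At the root, set $\mathcal D_t=\{-A,\dots,A\}$ for $1\le t\le T$.
> 2. When an internal child $I_i$ of $I$ opens, let $\mathcal D_t(I_i)$ consist of the cells under
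> $$\{z\in\mathcal D_t(I):i\in R_I(z)\}\ \cup\ \mathcal D_{t+1}(I).$$
> If $I_i$ has depth $j$ and $|\mathcal D_t(I_i)|>\kappa(4Cm)^jM^{T-t+1}$ for some $t$, output $\infty$.
> 3. When an internal node $I$ closes, compute $V_t^I$ on all states of the cells in $\mathcal D_t(I)$, for $t=1,\dots,T$. Keep these values and the summary of $I$. Discard the data of its children.
> 4. At the end of the stream, output $U_T^{\mathrm{root}}(0,|y|-|x|)$.

The demand sets decrease with $t$. By Step 2 and Proposition 6.1, all values needed in Steps 3 and 4 are available.

## 7. Properties of Estimate

### 7.1 Space analysis

**Claim 7.1.** *The probability that Step 2 outputs $\infty$ is $o(1)$.*

*Proof.* The root satisfies the size bound. Suppose that $I$, at depth $j$, satisfies it, and write $Q=\kappa(4Cm)^jM^{T-t+1}$. Note that $Q\ge\kappa M$.

The set $\mathcal D_t(I)$ is independent of the seed of $I$. Its elements have absolute value $O(N)$, so they are distinct modulo $N^2$. Each samples $i$ with probability at most $m/M$. By Proposition 5.3, except with probability $N^{-3}$,
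$$
|\mathcal D_t(I_i)|\le CM\Big(\frac{2mQ}M+\kappa+\frac QM\Big)\le4CmQ.
$$
Take a union bound over the at most $2NT$ pairs $(I_i,t)$. ∎

**Claim 7.2.** *The algorithm **Estimate** uses $N^{\delta+o(1)}\log^2n$ bits.*

*Proof.* We store data for the open nodes and their children, which are $O(HM)$ nodes in all. Each has a summary of $O(N^\delta\log n)$ bits, or fewer than $M$ phrases if it is a leaf.

Each node has at most $\kappa(4Cm)^HM^T$ demanded cells. Here $M^T\le MN^\delta$. Also $(4Cm)^H=N^{o(1)}$, because $\log m=o(\log M)$. A cell holds $M^{O(1)}$ dyadic numbers of $O(\log n)$ bits.

A call to **Refine** handles $M^{O(M)}=N^{o(1)}$ paths, whose weights have $O(T\log n)$ bits. Evaluating $U_0$ or a leaf table takes $O(\log^2n)$ further bits. ∎

### 7.2 Reliable cells

Fix a state of $I$ and a level $t\ge1$. From the description of trimmed means,
$$
Z_t(\pi)=\max_{\substack{J\subseteq[M]\\|J|=2\alpha M}}\Big(\sum_{i\in J}U_{t-1}^{I_i}(p_{i-1},p_i)+\sum_{i\notin J}U_t^{I_i}(p_{i-1},p_i)\Big). \tag{5}
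$$
So $Z_t\ge C_t\ge\mathrm{best}_t$. Two narrow paths differ by at most $2\ell/M^3$ in each coordinate. By Proposition 6.1, their values of $Z_t$ differ by at most $8\ell/M^2=W$. The same proposition shows that $\mathrm{best}_t$ is nonincreasing and that $\mathrm{best}_0-\mathrm{best}_T\le A\ell$. Lemma 5.6 now gives, for every narrow path,
$$
\sum_tr_t(\pi)\le\frac{88\log M}{M}\,\ell+4\alpha A\ell=(4\alpha+o(1))A\ell. \tag{6}
$$

Call $\pi\in\Pi$ *accurate* at level $t$ if $C_t(\pi)\le\hat Z_t(\pi)\le Z_t(\pi)$. A cell is *reliable* if, for each of its states and each $1\le t\le T$, the inaccurate paths carry less than an $\alpha$ fraction of $w_t$.

**Proposition 7.3.** *Each cell is unreliable with probability at most $M^{-100}$. In a reliable cell, $\mathrm{best}_t\le\hat q_t\le q_t$ for every state and every $1\le t\le T$.*

*Proof.* Fix the seeds strictly below $I$. This fixes the children's tables and all the weights $w_t$, and leaves $R_I(z)$ uniform. By Corollary 5.2 and Markov's inequality, a given state and level violate reliability with probability at most $2e^{-2\alpha^2m}/\alpha=M^{-\omega(1)}$. The cell has $M^{O(1)}$ pairs of a state and a level.

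Suppose the cell is reliable. The set $\{\hat Z_t\le\hat q_t\}$ carries at least an $\alpha$ fraction of the weight, so it contains an accurate path. This gives $\hat q_t\ge\mathrm{best}_t$. The accurate paths with $Z_t\le q_t$ carry more than an $\alpha$ fraction, and they satisfy $\hat Z_t\le q_t$. This gives $\hat q_t\le q_t$. ∎

## 8. Analysis of correctness

Assume that **Segment** does not abort, and write $\mathrm{est}=U_T^{\mathrm{root}}(0,|y|-|x|)$. This is defined by Section 6.1 whether or not Step 2 stops the algorithm.

**Claim 8.1.** *With probability $1-o(1)$, $\mathrm{est}\ge d-2N/M$.*

**Claim 8.2.** *If $d<N$, then with probability $1-o(1)$, $\mathrm{est}\le d+\varepsilon N$.*

*Proof of Theorem 4.1.* The space bound is Claim 7.2. The output is either $\infty$ or $\mathrm{est}$, so Claim 8.1 gives the lower bound. If $d<N$, then Lemma 5.4 and Claim 7.1 show that the output is $\mathrm{est}$ with probability $1-o(1)$. Claim 8.2 gives the upper bound. ∎

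### 8.1 Bounding the error from below

There are too many cells for all of them to be reliable. We show that the effect of unreliable cells is damped as it moves up the tree.

*Proof of Claim 8.1.* For an internal node, let $F(I,z)$ be the maximum of $(c_I-V_t^I)^+/\ell$ over all levels and all states in cell $z$. For a leaf put $F=0$. Step 4 of **Refine** ensures that $F\le A$.

Fix $I$ and $z$, and let $F_i$ be the maximum of $F(I_i,z')$ over the cells $z'$ under $z$. Since $c_{I_i}$ is 1-Lipschitz, (4) and Proposition 6.1 give
$$
U_t^{I_i}(p_{i-1},p_i)\ge c_{I_i}(p_{i-1},p_i)-F_i\ell/M
$$
on every path for a state $(a,b)$ in cell $z$. By Proposition 3.1, $\mathrm{best}_t\ge c_I(a,b)-\frac\ell M\sum_iF_i$ for all $t$. If the cell is reliable, Proposition 7.3 therefore yields
$$
F(I,z)\le\frac1M\sum_iF_i. \tag{7}
$$
The $F_i$ are independent, because they depend on the seeds of disjoint subtrees.

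Let $\eta=M^{-12}$. We prove by induction on the height $h$ of $I$ that
$$
\mathbb E\big[((F(I,z)-h\eta)^+)^4\big]\le\eta^7. \tag{8}
$$
This is trivial for leaves. For $h\ge1$, put $Y_i=(F_i-(h-1)\eta)^+$. Summing (8) over the cells under $z$ gives $\mathbb EY_i^4\le CM\eta^7$.

Let $Y'_i=Y_i$ if $Y_i>\eta$, and $Y'_i=0$ otherwise. For $1\le j\le4$,
$$
\sum_i\mathbb E(Y'_i)^j\le\eta^{-3}\sum_i\mathbb EY_i^4\le CM^2\eta^4\le1.
$$
Expand $(\sum_iY'_i)^4$ according to which indices coincide. There are 15 patterns, and 14 of them involve at least two distinct indices. By independence,
$$
\mathbb E\Big(\sum_iY'_i\Big)^4\le CM^2\eta^7+14(CM^2\eta^4)^2.
$$
If the cell is reliable, (7) gives $(F(I,z)-h\eta)^+\le\frac1M\sum_iY'_i$. So the left side of (8) is at most
$$
CM^{-2}\eta^7+14C^2\eta^8+A^4M^{-100}\le\eta^7,
$$
as required.

Since $H\eta\le1/M$, a root cell has $F>2/M$ with probability at most $M^4\eta^7$. Only $2A+1$ root cells affect $\mathrm{est}$. If none of them has $F>2/M$, then (4) gives $\mathrm{est}\ge d-2N/M$. ∎

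### 8.2 Expressing the error from above as a delay

Assume $d<N$, and use the notation of Section 5.4. For a live node $I$, consider the shifts of the optimal alignment at the boundaries of its children. Round the first and last down to multiples of $g$, and the others down to multiples of $g/M$.

Since $c^*(I)\le K\ell$, the result is a path $\pi_I$ for a state $s_I$. If $I$ is straight, then $\pi_I$ is narrow, because $2g\le\ell/(2M^3)$. Call $I$ *safe* if it is straight and the cell of $s_I$ is reliable.

Fix all seeds. We attach to each live or terminal node a probability distribution on the positive integers, written as a random variable $\tau_I$. Informally, $\tau_I$ is the level at which a random unit of the initial error disappears. We also define a lasting error $\mathrm{err}(I)$.

For a terminal node, let $\tau_I=1$. Let $\mathrm{err}(I)=A\ell$ if the node is expensive, and $\mathrm{err}(I)=0$ otherwise.

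For a live node, let $\mathrm{err}(I)=\sum_i\mathrm{err}(I_i)+12g$. Choose $i\in[M]$ uniformly, and draw $\bar\tau$ from the distribution of $\tau_{I_i}$. For $1\le t\le T$, define
$$
u_t=\max_{|J|=2\alpha M}\Pr[i\in J,\ \bar\tau=t],
$$
$$
\nu_t=\begin{cases}\min\big(\Pr[\bar\tau=t],\ u_t+r_t(\pi_I)/(A\ell)\big)&\text{if $I$ is safe},\\ \Pr[\bar\tau=t]&\text{otherwise}.\end{cases}
$$
Obtain $\tau_I$ from $\bar\tau$ by moving mass $\nu_t$ from $t$ to $t+1$, simultaneously for all $t\le T$. Thus $\tau_I-\bar\tau\in\{0,1\}$, and
$$
\Pr[\tau_I>t]=\Pr[\bar\tau>t]+\nu_t\qquad(1\le t\le T).
$$
We call $\nu(I)=\sum_t\nu_t$ the *delay* at $I$.

**Claim 8.3.** *For every live or terminal node and every $0\le t\le T$,*
$$
U_t^I(a_I,b_I)\le c^*(I)+\mathrm{err}(I)+A\ell\Pr[\tau_I>t].
$$

*Proof.* For $t=0$ and for terminal nodes, this follows from Lemma 5.4 and the exactness of the leaf tables. Let $I$ be live and $t\ge1$, and assume the claim for the children. Put
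$$
E=c^*(I)+\sum_i\mathrm{err}(I_i)+8g.
$$
Rounding to $\pi_I$ moves the arguments of the children's tables by at most $4g$ in total, and these tables are 2-Lipschitz. Hence, at the state $s_I$,
$$
\mathrm{best}_{t-1}\le C_{t-1}(\pi_I)\le E+A\ell\big(\Pr[\bar\tau>t]+\Pr[\bar\tau=t]\big).
$$
In the same way, (5) gives
$$
Z_t(\pi_I)\le E+A\ell\big(\Pr[\bar\tau>t]+u_t\big).
$$
If $I$ is safe, then Proposition 7.3 and (3) show that $\min(\mathrm{best}_{t-1},\hat q_t)\le Z_t(\pi_I)+r_t(\pi_I)$. So, whether or not $I$ is safe,
$$
\min(\mathrm{best}_{t-1},\hat q_t)\le E+A\ell\Pr[\tau_I>t].
$$
The lower cutoff in Step 4 of **Refine** is at most $c_I(s_I)\le c^*(I)+2g\le E$. Therefore $V_t^I(s_I)\le E+A\ell\Pr[\tau_I>t]$. Finally, (4) gives $U_t^I(a_I,b_I)\le V_t^I(s_I)+4g$. ∎

### 8.3 Bounding the total delay

Write $u(I)=\sum_tu_t$ for the part of the delay caused by trimming.

**Claim 8.4.** *For every choice of seeds,*
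$$
\sum_{I\text{ live}}\mathrm{wt}(I)\,u(I)\le\frac{3H}{\log(1/2\alpha)}.
$$

*Proof.* Let $\iota(I)$ be the mutual information between $i$ and $\bar\tau$ at $I$. Let $J_t$ attain the maximum defining $u_t$. Consider the event that $\bar\tau\le T$ and $i\in J_{\bar\tau}$. It has probability $u(I)$. If $i$ and $\bar\tau$ were independent, it would have probability at most $2\alpha$. The data processing inequality for relative entropy gives
$$
\iota(I)\ge u(I)\log(1/2\alpha)-1. \tag{9}
$$

Write $\mathrm{Ent}$ for Shannon entropy. The variable $\bar\tau$ is determined by $\tau_I$ and one bit, so
$$
\mathrm{Ent}(\tau_I)\ge\mathrm{Ent}(\bar\tau)-1=\frac1M\sum_i\mathrm{Ent}(\tau_{I_i})+\iota(I)-1.
$$
Multiply by $\mathrm{wt}(I)$ and sum over the live nodes. The entropies telescope, and they vanish at terminal nodes. Since $\tau_{\mathrm{root}}$ takes at most $H+1$ values,
$$
\sum_{I\text{ live}}\mathrm{wt}(I)(\iota(I)-1)\le\log(H+1)\le H.
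$$
The live nodes have total weight at most $H$. Hence $\sum_I\mathrm{wt}(I)(\iota(I)+1)\le3H$, and (9) finishes the proof. ∎

*Proof of Claim 8.2.* The states $s_I$ do not depend on the seeds. By Proposition 7.3, the live nodes for which the cell of $s_I$ is unreliable have expected total weight at most $HM^{-100}$. With probability $1-o(1)$ their weight is at most 1. In that case, by Lemma 5.5, the unsafe live nodes have total weight $o(H)$.

An unsafe node has delay at most 1. By (6), a safe node has delay at most $u(I)+4\alpha+o(1)$. Claim 8.4 and the choice of $\alpha$ give
$$
\mathbb E\,\tau_{\mathrm{root}}=1+\sum_{I\text{ live}}\mathrm{wt}(I)\nu(I)\le\Big(\frac{\varepsilon\delta}{4A}+o(1)\Big)H.
$$
Since $T\ge\delta H$, Markov's inequality gives $\Pr[\tau_{\mathrm{root}}>T]\le\varepsilon/(4A)+o(1)$.

The expensive terminal nodes have total span at most $d/K$. Therefore
$$
\mathrm{err}(\mathrm{root})\le\frac{Ad}K+\frac{12HN}{M^{12}}\le\Big(\frac\varepsilon4+o(1)\Big)N.
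$$
Claim 8.3 at the root now gives $\mathrm{est}\le d+(\varepsilon/2+o(1))N\le d+\varepsilon N$. ∎
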